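\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{On recovering a localized defect of a periodic Schr\"odinger operator from scattering data at one energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Bloch wave that travels through a three-dimensional crystal is scattered when it meets a defect. Does the scattering amplitude at a single energy determine the defect? When the crystal is replaced by empty space, the positive answer has been known since the 1980s. We show that the answer is positive for every smooth real periodic background potential. The defect can be any bounded real potential that decays faster than exponentially, and the energy can be any point of the spectrum outside a discrete set. No smallness, symmetry, or separability is assumed.

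In fact, a small part of the data suffices: the incoming and the outgoing quasimomenta can be confined to arbitrarily small pieces of the Fermi surface.

{\bf 2020 Mathematics Subject Classification:} 35R30, 35P25, 35J10, 81U40.

{\bf Keywords:} inverse scattering, fixed energy, periodic operator, defect, Fermi surface, Floquet theory
\end{abstract}

\section{Introduction}

One of the basic facts of inverse scattering theory is that a compactly supported potential in $\RR^3$ is determined by its scattering amplitude at one positive energy. This was proved by Novikov \cite{Nov1}, Nachman \cite{Nach}, and Ramm \cite{Ramm}, using the exponentially growing solutions of Faddeev \cite{Fad} and of Sylvester and Uhlmann \cite{SU}. It was later extended to exponentially decaying potentials \cite{ER,Nov2,UV}.

An impurity in a solid, however, sits in a periodic medium, and the waves it scatters are Bloch waves. The direct scattering theory for this situation is well developed \cite{GN1,GN2,Thomas}. The inverse problem has been solved on the line, with data at all energies \cite{Fir}, and at a fixed energy for discrete operators on the square lattice and on some other lattices \cite{AIM,IM}. To our knowledge, uniqueness at a fixed energy has remained open for continuous operators with a non-constant periodic background.

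There are two difficulties. First, the scattering amplitude involves only propagating waves. A crystal also carries infinitely many evanescent waves of the same energy, and a defect could conceivably be visible to those alone. For systems of equations this does happen (see Section~\ref{S:remarks}). Second, the background does not decay. Thus it cannot be treated as a perturbation when one constructs exponentially growing solutions in the whole space, and such solutions are needed unless the defect has compact support. We overcome both difficulties by a normal form of the periodic operator at large imaginary quasimomenta.

Section~\ref{S:main} describes the scattering problem and contains the main result (Theorem~\ref{T:main}), which is derived there from two auxiliary statements (Theorems~\ref{T:solve} and~\ref{T:growing}). These are proved in Sections~\ref{S:fermi} and~\ref{S:large}, respectively. Comments on the assumptions and on what is left open are collected in Section~\ref{S:remarks}.

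\section{Scattering by a defect}\label{S:main}

Let $\Gamma\subset\RR^3$ be a lattice with a fundamental cell $\Omega$. Its dual lattice $\Lambda=\{c: c\cdot\Gamma\subset2\pi\ZZ\}$ has a fundamental cell $\Omega^*$. We consider
$$H=-\Delta+V,\qquad V(x)=\sum_{c\in\Lambda}V_ce^{ic\cdot x},$$
where $V$ is real and infinitely smooth. Shifting the energy, we assume that $V_0=0$. A real energy $\lambda$ is fixed throughout. The dot product is extended to $\CC^3$ bilinearly, and $p^2=p\cdot p$.

Denote by $\EE$ the space of functions $f$ such that $e^{a|x|}f\in L^2(\RR^3)$ for all $a$. Denote by $\EE'$ the space of functions $u$ such that $e^{-a|x|}u\in L^2(\RR^3)$ for some $a$. A {\em defect} is a real function $W$ such that $e^{a|x|}W\in L^\infty(\RR^3)$ for all $a$. In particular, every bounded real function with compact support is a defect. Multiplication by a defect maps $\EE'$ into $\EE$.

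The {\em Floquet transform} of $f\in\EE$ is
$$\hat f(k)=\Big(\int e^{-i(k+c)\cdot x}f(x)\,dx\Big)_{c\in\Lambda},\qquad k\in\CC^3 .$$
The following is a form of the Paley--Wiener theorem (see \cite{Kbook}).

\begin{lemma}\label{L:PW}
The Floquet transform maps $\EE$ bijectively onto the space of entire $\ell^2(\Lambda)$-valued functions satisfying $\hat f(k+b)_c=\hat f(k)_{c+b}$ for all $b,c\in\Lambda$.
\end{lemma}

The transform turns $H-\lambda$ into multiplication by the operator
$$A(k)=\diag\big((k+c)^2-\lambda\big)+(V_{c-c'})_{c,c'\in\Lambda}$$
in $\ell^2(\Lambda)$. This is a holomorphic Fredholm family of index zero, and $A(k)^*=A(\bar k)$. Locally it is holomorphically equivalent to the direct sum of an identity operator and a finite square matrix. The determinant $D(k)$ of that matrix is defined up to a non-vanishing factor.

\begin{definition}
The {\em Fermi surface} $F\subset\CC^3/\Lambda$ is the set of $k$ for which $A(k)$ is not invertible. A point of $F$ is {\em regular} if $dD\ne0$ at this point. A {\em patch} is a non-empty relatively open subset of the set of real regular points.
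\end{definition}

The set $F$ is an analytic hypersurface \cite{Kbook}. For real $k$, let $\lambda_j(k)$ be the eigenvalues of $A(k)+\lambda$ in non-decreasing order. The range of $\lambda_j$ is a {\em spectral band}. A real point $k\in F$ is regular exactly when $\lambda=\lambda_j(k)$ is a simple eigenvalue and $\nabla\lambda_j(k)\neq0$. For every such point we fix a {\em Bloch wave} $\psi_k$, that is, a solution of $H\psi_k=\lambda\psi_k$ normalized in $L^2(\Omega)$ for which $e^{-ik\cdot x}\psi_k$ is periodic. Since $V$ is real, $\overline{\psi_k}$ is a multiple of $\psi_{-k}$.

Let $L^2_s$ be the space with the norm $\|(1+|x|)^sf\|_{L^2}$.

\begin{definition}
The energy $\lambda$ is {\em admissible} if it is an interior point of a spectral band and, for some $s>0$, the limit
$$G=\lim_{\varepsilon\downarrow0}(H-\lambda-i\varepsilon)^{-1}$$
exists in the norm of operators from $L^2_s$ to $L^2_{-s}$.
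\end{definition}

G\'erard and Nier \cite{GN1,GN2} proved that this limit exists for all real $\lambda$ outside a discrete set. Therefore, all points of the spectrum of $H$ outside a discrete set are admissible.

We will see that for a defect $W$ the operator $I+WG$ is invertible in $L^2_s$. The {\em scattering solution} with the incident wave $\psi_k$ is then
$$u_k=\psi_k-G(I+WG)^{-1}W\psi_k .$$
It satisfies
\begin{equation}\label{E:LS}
u_k+GWu_k=\psi_k,\qquad (H+W-\lambda)u_k=0 .
\end{equation}
The {\em scattering amplitude} is
$$t_W(k,k')=\int Wu_k\,\overline{\psi_{k'}}\,dx .$$
Up to normalization, this is the kernel of $S(\lambda)-I$, where $S(\lambda)$ is the scattering matrix of the pair $H$, $H+W$. We can now state our result.

\begin{theorem}\label{T:main}
Let $V$ be a smooth real periodic potential on $\RR^3$, and let $\lambda$ be admissible. Then patches exist, and the amplitude $t_W$ is well defined for every defect $W$. If $W_1,W_2$ are defects, $\mathcal U,\mathcal U'$ are patches, and
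$$t_{W_1}(k,k')=t_{W_2}(k,k')\quad\text{for all }k\in\mathcal U,\ k'\in\mathcal U',$$
then $W_1=W_2$.
\end{theorem}

In particular, no non-zero defect is invisible at an admissible energy, even for a narrow range of sources and detectors.

The proof rests on two statements. The first one says that the waves of a single patch detect every obstruction to solving the unperturbed equation in $\EE$.

\begin{theorem}\label{T:solve}
Let $\lambda$ be an interior point of a spectral band. Then patches exist. If $f\in\EE$ and $\int f\,\overline{\psi_k}\,dx=0$ for all $k$ in some patch, then $f=(H-\lambda)h$ for some $h\in\EE$.
\end{theorem}

The second one provides exponentially growing solutions in the perturbed crystal. We call a unit vector $\nu\in\RR^3$ {\em Diophantine} if, for some $\kappa>0$,
\begin{equation}\label{E:dioph}
|b\cdot\nu|\ge\kappa|b|^{-3}\quad\text{for all }b\in\Lambda\setminus\{0\}.
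\end{equation}
By the Borel--Cantelli lemma, almost all unit vectors are Diophantine.

\begin{theorem}\label{T:growing}
Let $W$ be a defect.
\begin{enumerate}
\item The equation $(H+W-\lambda)u=0$ has no non-zero solutions in $\EE$.
\item Let $\nu$ be Diophantine, let $\xi\in\RR^3$ be orthogonal to $\nu$, and let $\theta$ be a real unit vector orthogonal to both. Then for all large $R$ this equation has a solution $u=e^{ik\cdot x}(1+r)$ with
$$k=\xi/2+R\theta+iR\nu+O(R^{-1}),\qquad \|e^{-|x|}r\|_{L^2}=O(R^{-1/2}).$$
\end{enumerate}
\end{theorem}

{\bf Proof of Theorem \ref{T:main}.} We start with two observations. Let $h\in\EE$ and $\Delta h\in\EE$. Since
$$(H-\lambda-i\varepsilon)^{-1}(H-\lambda)h=h+i\varepsilon(H-\lambda-i\varepsilon)^{-1}h,$$
we have
\begin{equation}\label{E:left}
G(H-\lambda)h=h .
\end{equation}
Also, $h$ belongs to every exponentially weighted $H^2$ space and can be approximated there by test functions. Hence
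\begin{equation}\label{E:green}
\int u\,(H+W-\lambda)h\,dx=0\quad\text{whenever } u\in\EE',\ (H+W-\lambda)u=0 .
\end{equation}

{\em Step 1: $I+WG$ is invertible.} By elliptic regularity, $WG$ is compact in $L^2_s$, so it suffices to check injectivity. Let $f+WGf=0$. Then $f\in\EE$, and $\int Gf\,\bar f\,dx=-\int W|Gf|^2dx$ is real. Thus
$$\varepsilon\|(H-\lambda-i\varepsilon)^{-1}f\|^2=\im\int (H-\lambda-i\varepsilon)^{-1}f\cdot\bar f\,dx\longrightarrow0 .$$
In the Bloch expansion of the left side, keep only the band $\lambda_j$ and a small neighborhood of a real regular point. This part tends to a positive multiple of
$$\int_{\mathcal U_0}\Big|\int f\,\overline{\psi_k}\,dx\Big|^2\frac{dS(k)}{|\nabla\lambda_j(k)|},$$
where $\mathcal U_0$ is a patch. So this integral vanishes. By Theorem~\ref{T:solve}, $f=(H-\lambda)h$ with $h\in\EE$, and $Gf=h$ by (\ref{E:left}). Therefore $(H+W-\lambda)h=0$. Theorem~\ref{T:growing} gives $h=0$, and so $f=0$.

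{\em Step 2: if $f\in\EE$ and $\int fu_k\,dx=0$ for all $k\in\mathcal U$, then $\int fu\,dx=0$ for every solution $u\in\EE'$ of $(H+W-\lambda)u=0$.} Put $g=(I+WG)^{-1}f$. Then $g=f-WGg\in\EE$. Since $H$ is real, $G$ is symmetric with respect to the bilinear pairing. So, by (\ref{E:LS}),
$$0=\int(g+WGg)u_k\,dx=\int g\,(u_k+GWu_k)\,dx=\int g\psi_k\,dx .$$
Theorem~\ref{T:solve}, applied to the patch $-\mathcal U$, gives $g=(H-\lambda)h$ with $h\in\EE$. By (\ref{E:left}), $f=(H+W-\lambda)h$, and it remains to use (\ref{E:green}).

{\em Step 3: an orthogonality relation.} Let $u^{1}_k,u^{2}_k$ be the scattering solutions for $W_1,W_2$, where $k\in\mathcal U$. The equality of the amplitudes means that $W_1u^1_k-W_2u^2_k\in\EE$ is orthogonal to $\psi_{k'}$ for all $k'\in\mathcal U'$. By Theorem~\ref{T:solve}, (\ref{E:LS}), and (\ref{E:left}), the difference $u^1_k-u^2_k$ and its Laplacian belong to $\EE$. Moreover,
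$$(H+W_2-\lambda)(u^1_k-u^2_k)=(W_2-W_1)u^1_k .$$
Let $u^j\in\EE'$ be any solutions of $(H+W_j-\lambda)u^j=0$, $j=1,2$. Then (\ref{E:green}) shows that $\int(W_2-W_1)u^2u^1_k\,dx=0$ for all $k\in\mathcal U$. Applying Step~2 to $f=(W_2-W_1)u^2$ and $W=W_1$, we obtain
\begin{equation}\label{E:orth}
\int(W_2-W_1)\,u^1u^2\,dx=0 .
\end{equation}

{\em Step 4: conclusion.} Take $u^1$ from Theorem~\ref{T:growing} with the data $\xi,\nu,\theta$, and take $u^2$ with the data $\xi,-\nu,-\theta$. Their exponents add up to $\xi+O(R^{-1})$. As $R\to\infty$, relation (\ref{E:orth}) gives
$$\int(W_2-W_1)e^{i\xi\cdot x}dx=0 .$$
The vectors $\xi$ orthogonal to Diophantine directions are dense in $\RR^3$. Hence $W_1=W_2$. \qed

\section{Large imaginary quasimomenta}\label{S:large}

In this section $\nu$ is a fixed Diophantine vector and $R$ is sufficiently large. The constants in the estimates do not depend on $R$. We work in the tube
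$$T=\{p\in\CC^3: |\im p-R\nu|<20\},$$
where $A(k)$ turns out to be almost diagonalizable. The construction below is a version, for complex quasimomenta, of the gauge transform used at high energies (see, e.g., \cite{PS}).

\begin{lemma}\label{L:normal}
There are a holomorphic function $\sigma$ and holomorphic families of bounded operators $U,E$ on $T$ such that
$$U(k)^{-1}A(k)U(k)=B(k):=\diag\big(a(k+c)\big)+E(k),\qquad a(p)=p^2-\lambda+\sigma(p),$$
and, uniformly in $T$,
$$\sigma=O(R^{-1/2}),\qquad \|U-I\|=O(R^{-1/2}),\qquad \|E\|\le R^{-100}.$$
\end{lemma}

{\bf Proof.} Consider the families $X(k)$ with the matrix entries $X_{c+b,c}=x(k+c,b)$, where the symbols $x(\cdot,b)$ are holomorphic in $T$. They form a Banach algebra with the norm $\sum_b\sup_T|x(\cdot,b)|$, which dominates the operator norm. Let $H_0=\diag((k+c)^2)$. The commutator $[H_0,X]$ has the symbol $((p+b)^2-p^2)x(p,b)$. Put $n=202$ and $L=R^{1/10}$. By (\ref{E:dioph}), for $p\in T$ and $0<|b|\le nL$,
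\begin{equation}\label{E:denom}
|(p+b)^2-p^2|\ge2|b\cdot\im p|\ge R^{1/2}.
\end{equation}

Let $V'$ be the part of $V$ with the frequencies $|b|\le L$. Since $V$ is smooth, $V-V'$ has norm $O(R^{-101})$. Set $X_0=I$. For $1\le m\le n$, define successively
$$Y_m=V'X_{m-1}-\sum_{j=1}^{m-1}X_jD_{m-j},\qquad D_m=\text{the diagonal part of }Y_m,$$
and let $X_m$ be the solution of $[H_0,X_m]=D_m-Y_m$ with zero diagonal. The symbol of $Y_m$ is supported in $|b|\le mL$, so (\ref{E:denom}) applies. By induction, $Y_m$ and $D_m$ have norms $O(R^{-(m-1)/2})$, and $X_m$ has norm $O(R^{-m/2})$. Besides, $D_1=0$, because $V_0=0$.

Put $U=\sum_{m=0}^nX_m$, and define $\sigma$ by $\diag(\sigma(k+c))=\sum_{m=1}^nD_m$. Then
$$(H_0+V')U-U\Big(H_0+\sum_{m=1}^n D_m\Big)=V'X_n-\sum_{\substack{1\le j,m\le n\\ j+m>n}}X_jD_m=O(R^{-101}).$$
The commutator $[H_0,U]$ is bounded, so $U$ and $U^{-1}$ preserve the domain of $H_0$. This proves the lemma. \qed

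Thus, at every point $k\in F$ lying in $T$,
\begin{equation}\label{E:near}
|a(k+c)|\le R^{-100}\quad\text{for some }c\in\Lambda .
\end{equation}
Let us describe the zero set of $a$. By the Cauchy estimates, $\nabla\sigma=O(R^{-1/2})$ for $|\im p-R\nu|<19$. We write $p=w+z\nu$, where $z\in\CC$ and $w$ belongs to the complexified plane $\nu^\perp$, which we identify with $\CC^2$. If $|\im w|<10$, then $\im\partial_za\ge R$ in the strip $|\im z-R|<15$. Therefore, in this strip,
\begin{equation}\label{E:expand}
|a(w+z\nu)-a(w+z'\nu)|\ge R|z-z'| .
\end{equation}
Introduce the domains
$$\WW=\{\,||\re w|-R|<10,\ |\im w|<10\},\qquad \WW'=\{\,||\re w|-R|<2,\ |\im w|<2\}.$$
By Rouch\'e's theorem, for $w\in\WW$ the function $a(w+z\nu)$ has one zero in the strip, namely
\begin{equation}\label{E:sheet}
z(w)=i\sqrt{w^2-\lambda}+O(R^{-3/2}).
\end{equation}
We put $p(w)=w+z(w)\nu$. Separating the real and imaginary parts of $a$, one also sees that
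\begin{equation}\label{E:inW}
|\im z-R|\le\tfrac32,\quad |\im w|\le\tfrac32,\quad |a(w+z\nu)|\le R^{1/2}\quad\Longrightarrow\quad w\in\WW'.
\end{equation}

Set $\delta=R^{-30}$. A point $w\in\WW$ is called {\em good} if $|a(p(w)+c)|\ge\delta$ for all $c\in\Lambda\setminus\{0\}$. Otherwise it is called {\em bad}. Choose $O(R)$ real points $R\theta_j$ on the circle of radius $R$ in $\nu^\perp$, with consecutive points at distance at most $1$. Let $B_j\subset\WW$ be the ball of radius $5$ centered at $R\theta_j$. The concentric balls of radius $4$ cover $\WW'$. Volume in $\CC^2$ means the four-dimensional Lebesgue measure.

\begin{lemma}\label{L:good}
\begin{enumerate}
\item The points of $B_j$ that lie within distance $\delta$ of a bad point of $B_j$ form a set of volume $O(R^3\delta^2)$.
\item There is a path connected set $\mathcal G$ of good points whose complement in $\bigcup B_j$ has volume $O(R^4\delta)$.
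\item Let $w$ be good. In the ball $|k-p(w)|<\delta R^{-2}$ there is a holomorphic function $q(k)=a(k)+O(R^{-100})$ that can serve as the local determinant $D$, and
\begin{equation}\label{E:inverse}
\|A(k)^{-1}\|\le C\big(|q(k)|^{-1}+\delta^{-1}\big).
\end{equation}
The disc $\{w+z\nu:|z-z(w)|<\delta R^{-2}/2\}$ contains exactly one point $k(w)$ of $F$. This point is regular, depends continuously on the good point $w$, and equals $p(w)+O(R^{-100})$. The kernel of $A(k(w))$ is spanned by a vector $e_0+O(R^{-1/2})$, where $e_0\in\ell^2(\Lambda)$ is the basis vector at $c=0$.
\end{enumerate}
\end{lemma}

{\bf Proof.} 1. For $|c|>3R$ one has $|a(p(w)+c)|\ge R^2$, so only $O(R^3)$ vectors $c$ matter. Consider
$$g_c(w):=a(p(w)+c)=2c\cdot p(w)+c^2+\sigma(p(w)+c)-\sigma(p(w)).$$
Implicit differentiation gives $\nabla z=i\theta_j+O(R^{-1})$ in $B_j$. Hence
$$\nabla g_c=2\big(c_\perp+i(c\cdot\nu)\theta_j\big)+O(|c|R^{-1/2}),$$
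where $c_\perp$ is the projection of $c$ onto $\nu^\perp$. The constant vector in the parentheses has length $|c|$. So the derivative of $g_c$ in a suitable fixed complex direction equals $2|c|(1+o(1))$ throughout $B_j$. It follows that the set $\{|g_c|<\eta\}\cap B_j$ has volume $O(\eta^2|c|^{-2})$. The $\delta$-neighborhood of $\{|g_c|<\delta\}$ in $B_j$ lies in such a set with $\eta=C|c|\delta$. It remains to sum over $c$.

2. Let $N\subset B_j$ be the set from the first statement. If the segment between $w,w'\in B_j$ contains a bad point, then $(1-t)w+tw'\in N$ for $t$ in an interval of length at least $\delta/10$. On the other hand, integrating first in $w$ for $t\le1/2$ and first in $w'$ for $t>1/2$, we get
$$\int_0^1\!\!\int_{B_j}\!\int_{B_j}\mathbf 1_N((1-t)w+tw')\,dw\,dw'\,dt\le16\operatorname{vol}(B_j)\operatorname{vol}(N).$$
So such pairs $(w,w')$ form a set of measure $O(R^3\delta)$. By Fubini's theorem, some point of $B_j$ is joined by segments of good points to all of $B_j$ except for a set of volume $O(R^3\delta)$. The resulting sets for consecutive balls intersect, and we take their union as $\mathcal G$.

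3. In the indicated ball, $|a(k+c)|\ge\delta/2$ for all $c\ne0$. Hence the block $B'$ of $B(k)$ obtained by deleting the row and the column $c=0$ is invertible, and $\|B'^{-1}\|\le4/\delta$. Let $q$ be the Schur complement of $B'$. Then $q=a+O(R^{-100})$, and the block inversion formula gives (\ref{E:inverse}). By (\ref{E:expand}) and Rouch\'e's theorem, $q$ has exactly one zero in the disc, and this zero is simple. The corresponding null vector of $B$ is $e_0+O(R^{-100}/\delta)$. Applying $U$ to it completes the proof. \qed

The next estimate replaces the standard bound for Faddeev's Green function. The point is that two zeros of the diagonal of $B(k)$ meet in real codimension four, so a suitably chosen three-dimensional torus $\im k=\rho$ avoids all such meetings.

\begin{lemma}\label{L:integral}
There is $\rho\in\RR^3$ with $|\rho-R\nu|<R^{-2}$ such that
$$\int_{\Omega^*}\|A(\eta+i\rho)^{-1}\|\,d\eta=O(R^{-1/2}).$$
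\end{lemma}

{\bf Proof.} By the first part of Lemma~\ref{L:good}, the bad points of $\WW'$ can be covered by $O(R^4\delta^{-2})$ balls of radius $\delta$. The map $w\mapsto\im p(w)$ is uniformly Lipschitz. So the $\delta$-neighborhood in $\RR^3$ of the image of these bad points has measure $O(R^4\delta)=O(R^{-26})$. We choose $\rho$ outside this neighborhood, with $|\rho-R\nu|<R^{-2}$.

The real vectors $y$ with $|a(y+i\rho)|<R^{1/2}$ lie in the solid torus
$$y=(R+s)\theta+t\nu,\qquad \theta\perp\nu,\quad|\theta|=1,\quad |s|,|t|<1 .$$
On each of its meridian squares $\theta=\mathrm{const}$ we have
\begin{equation}\label{E:meridian}
\partial_sa=2R+O(1),\qquad\partial_ta=2iR+O(1).
\end{equation}
So $(s,t)\mapsto a$ is injective there, with the Jacobian at least $R^2$. Since $dy\le CR\,ds\,dt\,d\theta$, it follows that
\begin{equation}\label{E:model}
\int_{|a(y+i\rho)|<R^{1/2}}\frac{dy}{|a(y+i\rho)|}=O(R^{-1/2}).
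\end{equation}

Put $m(\eta)=\min_c|a(\eta+c+i\rho)|$. Where $m\ge\delta R^{-2}$, Lemma~\ref{L:normal} gives $\|A^{-1}\|\le C/m$. The set where $m\ge R^{1/2}$ therefore contributes $O(R^{-1/2})$ to the integral. By (\ref{E:model}), so does the set where $\delta R^{-2}\le m<R^{1/2}$.

It remains to integrate $\|A(y+i\rho)^{-1}\|$ over the set where $|a(y+i\rho)|<\delta R^{-2}$. Write a point of this set as $y+i\rho=w+z\nu$. By (\ref{E:inW}) and (\ref{E:expand}), $w\in\WW'$ and $|y+i\rho-p(w)|\le\delta R^{-3}$. By the choice of $\rho$, the point $w$ is good. The part of our set in one meridian square lies in a disc of radius $O(\delta R^{-3})$, so a single function $q$ from Lemma~\ref{L:good} is defined on that disc. By the Cauchy estimates, $q$ also satisfies (\ref{E:meridian}) there. Hence the integral of $|q|^{-1}+\delta^{-1}$ over the disc is $O(\delta R^{-4})$. By (\ref{E:inverse}), the remaining contribution is $O(\delta R^{-3})$. \qed

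\medskip
{\bf Proof of Theorem \ref{T:growing}.} Let $Z_1$ and $Z_\infty$ be the spaces with the norms $\sum_{\gamma\in\Gamma}\|f\|_{L^2(\Omega+\gamma)}$ and $\sup_{\gamma\in\Gamma}\|f\|_{L^2(\Omega+\gamma)}$. Multiplication by $W$ is bounded from $Z_\infty$ to $Z_1$. For $f\in Z_1$ and real $\eta$, one has $\|\hat f(\eta)\|\le C\|f\|_{Z_1}$. With $\rho$ from Lemma~\ref{L:integral}, define
$$G_\rho f(x)=(2\pi)^{-3}\int_{\Omega^*}\sum_{c\in\Lambda}e^{i(\eta+c)\cdot x}\big(A(\eta+i\rho)^{-1}\hat f(\eta)\big)_c\,d\eta .$$
By that lemma, $G_\rho:Z_1\to Z_\infty$ has norm $O(R^{-1/2})$. Also,
$$e^{\rho\cdot x}(H-\lambda)e^{-\rho\cdot x}G_\rho f=f$$
in the sense of distributions. For large $R$, the operator $G_\rho W$ in $Z_\infty$ has norm less than $1/2$.

If $u\in\EE$ solves the equation, then $A(k)\hat u(k)=-\widehat{Wu}(k)$ for all $k\in\CC^3$. Taking $\im k=\rho$, we get $e^{\rho\cdot x}u=-G_\rho W(e^{\rho\cdot x}u)$. Hence $u=0$, which is the first statement.

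For the second one, Lemma~\ref{L:good} allows us to choose a good $w$ within distance $1/R$ of $\xi/2+R\theta$. By (\ref{E:sheet}), the point $k=k(w)$ has the required form, and $\im k-\rho=O(R^{-1})$. The null vector of $A(k)$ gives a solution $\psi=e^{ik\cdot x}\phi$ of $H\psi=\lambda\psi$, where $\phi$ is periodic and $\|\phi-1\|_{L^2(\Omega)}=O(R^{-1/2})$. The functions $We^{\rho\cdot x}\psi$ are bounded in $Z_1$ uniformly in $R$. So the equation
$$r_0+G_\rho Wr_0=-G_\rho(We^{\rho\cdot x}\psi)$$
has a solution with $\|r_0\|_{Z_\infty}=O(R^{-1/2})$. The function $u=\psi+e^{-\rho\cdot x}r_0$ has all the required properties. \qed

\section{The Fermi surface and solvability}\label{S:fermi}

To prove Theorem~\ref{T:solve}, we need to know that every part of $F$ can be reached from a patch by analytic continuation. In other words, $F$ has to be irreducible. This property is classical for separable potentials and has long been expected in general \cite{BKT,KV1}. We know of no published proof in the generality needed here, so we include one. All components below are irreducible components in $\CC^3/\Lambda$.

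\begin{lemma}\label{L:ray}
For every Diophantine $\nu$ there is a component $\mathcal C(\nu)$ of $F$, containing regular points, such that for all large $R$ no other component meets the torus $\im k=R\nu$.
\end{lemma}

{\bf Proof.} The points $k(w)$, $w\in\mathcal G$, form a connected set of regular points. So they belong to one component $\mathcal C_R$. We claim that every component $F_1$ containing a point $k^0=w^0+z^0\nu$ with $|\im k^0-R\nu|<1$ coincides with $\mathcal C_R$.

Within distance $1$ of $k^0$, only $O(R^3)$ of the functions $a(k+c)$ can be smaller than $1$ in modulus. By (\ref{E:expand}), for each such $c$ the set
$$\{z:|z-z^0|<\tfrac12,\ |a(w^0+z\nu+c)|\le R^{-3}\}$$
has diameter at most $2R^{-4}$. So there is a circle $|z-z^0|=r$ with $1/4<r<1/2$ that misses all these sets. For $z$ on this circle and $|w-w^0|<R^{-5}$, we have $|a(w+z\nu+c)|\ge R^{-3}/2$ for all $c$. By (\ref{E:near}), these points are not in $F$. Consequently, the part of the hypersurface $F_1$ in $\{|z-z^0|<r,\ |w-w^0|<R^{-5}\}$ projects properly, with finite fibers, to the ball $|w-w^0|<R^{-5}$. This projection is therefore onto.

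The ball has volume of order $R^{-20}$. The points $w$ for which $w+c_\perp\in\WW'\setminus\mathcal G$ for at least one of our $O(R^3)$ vectors $c$ form a set of volume $O(R^7\delta)=O(R^{-23})$. Choose $w$ in the ball outside this set, and a point $k\in F_1$ over it. Choose $c$ as in (\ref{E:near}). By (\ref{E:inW}), $w+c_\perp\in\WW'$, and so $w+c_\perp\in\mathcal G$. By (\ref{E:expand}) and the uniqueness in Lemma~\ref{L:good}, $k+c=k(w+c_\perp)$. Thus $F_1$ passes through a regular point of $\mathcal C_R$, which proves the claim.

Finally, $\mathcal C_R$ contains points with $|\im k-R\nu|<1/2$. By the claim, $\mathcal C_{R'}=\mathcal C_R$ when $|R-R'|<1/2$. So $\mathcal C_R$ does not depend on the large number $R$. \qed

\medskip
A basis $\gamma_1,\gamma_2,\gamma_3$ of $\Gamma$ identifies $\CC^3/\Lambda$ with $(\CC^*)^3$ through the coordinates $\zeta_j=e^{ik\cdot\gamma_j}$. A hypersurface is {\em algebraic} if it is the zero set of a Laurent polynomial in these coordinates.

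\begin{lemma}\label{L:algebraic}
Let $\nu_1,\nu_2,\nu_3\in\RR^3$ be linearly independent. Let $F_1\subset\CC^3/\Lambda$ be an analytic hypersurface that misses the tori $\im k=\pm R\nu_j$ for all large $R$. Then $F_1$ is algebraic.
\end{lemma}

{\bf Proof.} The line bundle of the divisor $F_1$ is trivial on a torus that $F_1$ misses. This torus is a deformation retract of the Stein manifold $(\CC^*)^3$. Hence the bundle is holomorphically trivial, and $F_1$ is the divisor of a holomorphic function $P$.

The Ronkin function $N(\rho)$, which is the mean value of $\log|P|$ over the torus $\im k=\rho$, is convex. It is locally affine on the open set of $\rho$ for which this torus misses $F_1$ (see \cite{PR}). So it grows at most linearly along our six rays. By convexity, $N(\rho)\le C(1+|\rho|)$, and thus $N$ is globally Lipschitz.

Fix $|\zeta_2|$ and $|\zeta_3|$. By Jensen's formula, the number of zeros of $P(\cdot,\zeta_2,\zeta_3)$ in $\CC^*$, averaged over the arguments of $\zeta_2,\zeta_3$, equals the total increase of the derivative of $N$ with respect to $\log|\zeta_1|$. It is therefore uniformly bounded. The same holds for the other two variables. The volume of $F_1$ in the product Fubini--Study metric of $(\mathbb P^1)^3$ is the sum of the integrals of these three counting functions over $(\mathbb P^1)^2$, so it is finite.

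By Bishop's theorem \cite{Bishop}, a pure-dimensional analytic set of finite volume extends analytically across a proper analytic subset of the ambient manifold. Thus the closure of $F_1$ in $(\mathbb P^1)^3$ is analytic. By Chow's theorem it is algebraic. \qed

\begin{lemma}\label{L:noalg}
No component of $F$ is algebraic.
\end{lemma}

{\bf Proof.} Suppose that $F$ contains the zero set of $P(k)=\sum_{s\in S}P_se^{ik\cdot s}$, where $S\subset\Gamma$ is finite, $|S|\ge2$, and all $P_s\ne0$. Choose a one-dimensional face of the convex hull of $S$, an endpoint $s_0$ of this face, and the primitive vector $\gamma\in\Gamma$ pointing along it from $s_0$. Put $e=\gamma/|\gamma|$. Choose a unit vector $\omega\perp e$ such that $\omega\cdot s$ attains its minimum over $S$ exactly on this face. For real $\eta\perp e$ and bounded $\tau\in\CC$,
$$e^{-ik\cdot s_0}P(k)=Q(e^{i\tau|\gamma|})+O(e^{-\alpha R}),\qquad k=\eta+iR\omega+\tau e .$$
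Here $\alpha>0$, and $Q$ is a non-constant polynomial with $Q(0)\neq0$. Fix $\tau_0$ with $Q(e^{i\tau_0|\gamma|})=0$. By Rouch\'e's theorem, for every $\eta$ there is a point of $F$ exponentially close to $\eta+iR\omega+\tau_0e$.

At a point $k\in F$, one has $|(k+c)^2-\lambda|\le\|V\|_\infty$ for some $c$, and then $|\re k+c|=O(R)$. Hence, with $K=\|V\|_\infty+1$,
\begin{equation}\label{E:cover}
\min_{c\in\Lambda}\big|(\eta+iR\omega+\tau_0e+c)^2-\lambda\big|\le K\quad\text{for all real }\eta\perp e .
\end{equation}

The lattice $\Lambda$ is the union of the layers $c\cdot e=jh$, where $j\in\ZZ$ and $h=2\pi/|\gamma|$. Each layer is a coset of the two-dimensional lattice $\Lambda\cap e^\perp$. Put $\mu_j=(\tau_0+jh)^2-\lambda$. By (\ref{E:cover}), the area of a cell of $\Lambda\cap e^\perp$ does not exceed the sum of the areas of the sets
$$M_j=\{\eta\in e^\perp:|(\eta+iR\omega)^2+\mu_j|\le K\}.$$
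Let $\eta_1,\eta_2$ be orthonormal coordinates in $e^\perp$ with $\eta_1=\eta\cdot\omega$. On $M_j$,
$$|2R\eta_1+\im\mu_j|\le K,\qquad|\eta_1^2+\eta_2^2-R^2+\re\mu_j|\le K .$$
So $M_j$ is empty unless $j=O(R)$. The first inequality confines $\eta_1$ to a bounded interval of length $K/R$. For a fixed $\eta_1$, the second one confines $\eta_2$ to a set of measure $O((1+|Y|)^{-1/2})$, where $Y=R^2-j^2h^2+O(R)$. For all but $O(R^{1/2})$ values of $j$ we have $|Y|\ge R^{3/2}$. The sum of the areas is therefore
$$O\big(R^{-1}(R^{1/2}+R\cdot R^{-3/4})\big)=O(R^{-1/2}),$$
a contradiction for large $R$. \qed

\begin{lemma}\label{L:irred}
Let $\lambda$ be an interior point of a spectral band. Then $F$ is irreducible, its non-regular points form an analytic set of dimension at most one, and patches exist.
\end{lemma}

{\bf Proof.} For some $j$, the continuous function $\lambda_j-\lambda$ takes both signs. So the real points of $F$ separate the torus $\RR^3/\Lambda$, and thus form a real analytic set of dimension two. Let $F_0$ be a component whose real part has dimension two.

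The real part of a complex analytic set of dimension at most one has dimension at most one. Since $F$ is invariant under $k\mapsto\bar k$, it follows that $F_0$ coincides with its complex conjugate. In particular, if $F_0$ misses the torus $\im k=\rho$, then it also misses the torus $\im k=-\rho$.

Suppose that $\mathcal C(\nu)\neq F_0$ for three linearly independent Diophantine vectors $\nu$. Then $F_0$ is algebraic by Lemmas~\ref{L:ray} and~\ref{L:algebraic}, which contradicts Lemma~\ref{L:noalg}. So $\mathcal C(\nu)=F_0$ for all Diophantine $\nu$ outside some plane through the origin. Choose three linearly independent Diophantine vectors $\nu_j$ outside this plane. Any component other than $F_0$ misses the tori $\im k=\pm R\nu_j$ for large $R$. By the same lemmas, there is no such component. Thus $F=F_0$.

By Lemma~\ref{L:ray}, $F$ has regular points. So the non-regular ones form a proper analytic subset of $F$, whose dimension is at most one. This subset cannot contain the whole real part of $F$. \qed

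\medskip
The final step is the division argument of Kuchment and Vainberg \cite{KV1,KV2}.

\medskip
{\bf Proof of Theorem \ref{T:solve}.} Patches exist by Lemma~\ref{L:irred}. Consider the function $A(k)^{-1}\hat f(k)$, which is holomorphic outside $F$. Near a regular point it has the form $g(k)/D(k)$, with $g$ holomorphic. The kernel of $A(k)$ at such a point is one-dimensional, and $g(k)=0$ at $k\in F$ exactly when $\hat f(k)$ lies in the range of $A(k)$.

For $k$ in the given patch, $A(k)$ is self-adjoint and its kernel is spanned by the Fourier coefficients of $e^{-ik\cdot x}\psi_k$. So the assumption says that $g$ vanishes on the patch. A patch is a totally real submanifold of maximal dimension in the complex surface $F$. Hence $g$ vanishes on an open subset of $F$.

By Lemma~\ref{L:irred}, the regular points form a connected manifold. By analytic continuation, the numerators $g$ vanish at all regular points. Thus $A(k)^{-1}\hat f(k)$ extends holomorphically across them. The remaining points of $F$ have codimension at least two in $\CC^3$, and so are removable as well.

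We have obtained an entire function with the translation property of Lemma~\ref{L:PW}. It is therefore the Floquet transform of some $h\in\EE$, and $(H-\lambda)h=f$. \qed

\section{Remarks}\label{S:remarks}

\begin{itemize}

\item Theorem~\ref{T:main} does not extend to systems. For the operator $\diag(-\Delta,-\Delta+M)$ at an energy $0<\lambda<M$, only the first channel propagates. A small defect placed in the second channel does not affect the scattering amplitude. The Fermi surface in this example has a component without real points.

\item The passage from scattering solutions to exponentially growing ones in Steps 2 and 3 of the proof of Theorem~\ref{T:main} follows the scheme used for $V=0$ by Uhlmann and Vasy \cite{UV}. Step 4 is the argument of \cite{SU}. For compactly supported defects, the solutions of \cite{SU} in a ball could be used in that step. For defects with unbounded support we need the global estimate of Lemma~\ref{L:integral}.

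\item Liu \cite{Liu} has recently proved irreducibility of the Bloch variety, in which the energy is one of the variables. His proof also uses imaginary rays in irrational directions and lattice translations. That theorem does not give Lemma~\ref{L:irred}, since the section of an irreducible variety at a fixed energy can be reducible. The use of large imaginary quasimomenta goes back to Thomas \cite{Thomas}.

\item For $V=0$, decay at any fixed exponential rate suffices for uniqueness \cite{Nov2}. We have not proved this for a periodic background. The Floquet transforms are then holomorphic only in a bounded tube, and the part of $F$ in that tube need not be irreducible.

\item We have treated only smooth backgrounds in dimension three. Smoothness gives the small remainder in Lemma~\ref{L:normal}. The dimension is essential for the area count in Lemma~\ref{L:noalg}, which would have to be replaced in higher dimensions.

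\end{itemize}

\begin{thebibliography}{99}

\bibitem{AIM} K.~Ando, H.~Isozaki, H.~Morioka, Inverse scattering for Schr\"odinger operators on perturbed lattices, Ann. Henri Poincar\'e 19 (2018), 3397--3455.

\bibitem{BKT} D.~B\"attig, H.~Kn\"orrer, E.~Trubowitz, A directional compactification of the complex Fermi surface, Compositio Math. 79 (1991), 205--229.

\bibitem{Bishop} E.~Bishop, Conditions for the analyticity of certain sets, Michigan Math. J. 11 (1964), 289--304.

\bibitem{ER} G.~Eskin, J.~Ralston, Inverse scattering problem for the Schr\"odinger equation with magnetic potential at a fixed energy, Comm. Math. Phys. 173 (1995), 199--224.

\bibitem{Fad} L.~D.~Faddeev, Increasing solutions of the Schr\"odinger equation, Soviet Phys. Dokl. 10 (1966), 1033--1035.

\bibitem{Fir} N.~E.~Firsova, The direct and inverse scattering problems for the one-dimensional perturbed Hill operator, Math. USSR Sb. 58 (1987), 351--388.

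\bibitem{GN1} C.~G\'erard, F.~Nier, The Mourre theory for analytically fibered operators, J. Funct. Anal. 152 (1998), 202--219.

\bibitem{GN2} C.~G\'erard, F.~Nier, Scattering theory for the perturbations of periodic Schr\"odinger operators, J. Math. Kyoto Univ. 38 (1998), 595--634.

\bibitem{IM} H.~Isozaki, H.~Morioka, Inverse scattering at a fixed energy for discrete Schr\"odinger operators on the square lattice, Ann. Inst. Fourier 65 (2015), 1153--1200.

\bibitem{Kbook} P.~Kuchment, {\em Floquet Theory for Partial Differential Equations}, Birkh\"auser, Basel, 1993.

\bibitem{KV1} P.~Kuchment, B.~Vainberg, On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials, Comm. Partial Differential Equations 25 (2000), 1809--1826.

\bibitem{KV2} P.~Kuchment, B.~Vainberg, On the structure of eigenfunctions corresponding to embedded eigenvalues of locally perturbed periodic graph operators, Comm. Math. Phys. 268 (2006), 673--686.

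\bibitem{Liu} W.~Liu, Irreducibility of the Bloch variety for periodic Schr\"odinger operators in arbitrary dimension, arXiv:2609.16763.

\bibitem{Nach} A.~Nachman, Reconstructions from boundary measurements, Ann. of Math. 128 (1988), 531--576.

\bibitem{Nov1} R.~G.~Novikov, A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$, Funct. Anal. Appl. 22 (1988), 263--272.

\bibitem{Nov2} R.~G.~Novikov, The inverse scattering problem at fixed energy for the three-dimensional Schr\"odinger equation with an exponentially decreasing potential, Comm. Math. Phys. 161 (1994), 569--595.

\bibitem{PS} L.~Parnovski, A.~V.~Sobolev, Bethe--Sommerfeld conjecture for periodic operators with strong perturbations, Invent. Math. 181 (2010), 467--540.

\bibitem{PR} M.~Passare, H.~Rullg\aa rd, Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope, Duke Math. J. 121 (2004), 481--507.

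\bibitem{Ramm} A.~G.~Ramm, Recovery of the potential from fixed-energy scattering data, Inverse Problems 4 (1988), 877--886.

\bibitem{SU} J.~Sylvester, G.~Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987), 153--169.

\bibitem{Thomas} L.~E.~Thomas, Time dependent approach to scattering from impurities in a crystal, Comm. Math. Phys. 33 (1973), 335--343.

\bibitem{UV} G.~Uhlmann, A.~Vasy, Fixed energy inverse problem for exponentially decreasing potentials, Methods Appl. Anal. 9 (2002), 239--248.

\end{thebibliography}

\end{document}
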